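\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{intt}{Theorem}
\renewcommand{\theintt}{\Alph{intt}}
\newtheorem{intc}[intt]{Corollary}
\newtheorem*{ques}{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{even}}

\begin{document}
\begin{center}
\Large{Twisted sectors of global quotient orbifolds\\ and isometry-invariant geodesics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The loop space of a global quotient orbifold is assembled from twisted path spaces. Grove's question, whether every isometry of a closed simply connected manifold has an invariant geodesic, asks whether the energy on such a space always has a nonconstant critical point. We give an affirmative answer for all manifolds of nonnegative scalar curvature. Consequently, among closed manifolds of nonnegative Ricci curvature only flat ones have isometries without invariant geodesics. With no curvature assumption, we give an affirmative answer on $S^3\times S^3$ and for isometries of order twice a prime. We also exhibit a periodic homeomorphism of $S^3\times S^3$ with contractible twisted path space, so the question cannot be decided by the homotopy theory of the action alone.
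\end{abstract}

\section{Introduction}
The twisted path space of a map $f:M\to M$ is
\[
P_fM=\{\sigma:[0,1]\to M \mid \sigma(1)=f(\sigma(0))\}.
\]
For $f=\mathrm{id}$ it is the free loop space $LM$. If a finite group $G$ acts on $M$, then by Lupercio, Uribe and Xicot\'encatl \cite{LUX} the loop space of the orbifold $[M/G]$ is the Borel construction of $\coprod_{g\in G}P_gM$. The spaces $P_gM$ are its \emph{twisted sectors}. Asao \cite{A} computed the loop homology ring of $[M/G]$ for certain subgroups $G$ of a path connected group acting on $M$. In that situation every sector is homotopy equivalent to $LM$. For a general action it is not even known whether a sector must contain anything beyond the constant paths at fixed points.

This problem has a classical geometric form. Let $f$ be an isometry of a closed Riemannian manifold. A nonconstant geodesic $c:\R\to M$ is \emph{$f$-invariant} if $f(c(t))=c(t+1)$ for all $t$. These geodesics are the nonconstant critical points of the energy on $P_fM$. For $f=\mathrm{id}$ they exist by the theorem of Lyusternik and Fet, while a quarter turn of the square torus has none. The following question goes back to Grove's work \cite{Gr1,Gr2}; see also \cite{GH,PP}.

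\begin{ques}
Does every isometry of a closed simply connected Riemannian manifold of positive dimension have an invariant geodesic?
\end{ques}

The known answers come from the homotopy groups of $P_fM$.
\begin{itemize}
\item Grove \cite{Gr1} proved existence when $f$ is homotopic to the identity or has no fixed point. In general, he showed that $1-f_*$ is bijective on all homotopy groups if $f$ has no invariant geodesic. This also settles isometries of prime power order.
\item Grove and Halperin \cite{GH} proved existence when $M$ is rationally hyperbolic or has odd dimension.
\item Papadima and P\u{a}unescu \cite{PP} proved existence for a class of manifolds whose cohomology resembles that of homogeneous spaces of equal rank.
\end{itemize}
For results on the number of invariant geodesics, see \cite{GHV,MM}.

What remains are the rationally elliptic manifolds of even dimension. Homogeneous spaces are elliptic, and Bott's conjecture predicts that all closed simply connected manifolds of nonnegative sectional curvature are. The purpose of this paper is to answer the question for a class of manifolds that contains all of these. Throughout, manifolds denoted by $M$ are closed, connected and of dimension $n>0$. Our main theorem is the following.

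\begin{intt}\label{A}
Let $f$ be an isometry of a Riemannian manifold $M$ with finite fundamental group. Suppose that $f$ preserves some metric $m_0$ of nonnegative scalar curvature, for instance the given one. Then $f$ has an invariant geodesic.

If $m_0$ is not Ricci-flat and $f$ has finitely many fixed points, then $f$ has an invariant geodesic of Morse index at most $1$.
\end{intt}

This gives a complete answer in nonnegative Ricci curvature, for any fundamental group.

\begin{intc}\label{B}
Let $f$ be an isometry of $M$.
\begin{itemize}
\item[(i)] Suppose $\Ric\ge0$. Then $f$ has no invariant geodesic if and only if $M$ is flat and no lift of $f$ to $\R^n$ has a linear part with eigenvalue $1$.
\item[(ii)] Suppose $n\ge2$, $\Ric\ge n-1$, and $f$ has finitely many fixed points. Then there is an invariant geodesic $c$ such that $c|_{[0,1]}$ has length at most $2\pi$.
\end{itemize}
\end{intc}

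Without any curvature assumption we prove the following.

\begin{intt}\label{C}
An isometry $f$ of a simply connected Riemannian manifold $M$ has an invariant geodesic in each of the following cases.
\begin{itemize}
\item[(i)] The order of $f$ is $2p$, where $p$ is a prime.
\item[(ii)] $M$ is diffeomorphic to $S^3\times S^3$.
\end{itemize}
\end{intt}

Theorem \ref{C} is out of reach of the homotopy groups of $P_fM$. In Example \ref{ex} we give a homeomorphism $f$ of $S^3\times S^3$ of order $6$, with exactly one fixed point, such that $P_fM$ is contractible. It fails to be smooth only at the fixed point.

Our proofs use index theory at that point. That a single fixed point forces an equivariant index to be nonzero is an idea of Atiyah and Bott \cite{AB}, and the vanishing theorem we use is Lichnerowicz's. We add two things. The absence of invariant geodesics forces $M$ to be spin (Proposition \ref{spin}). Moreover, the equivariant signature of an elliptic manifold can be computed from its rational homotopy groups (Proposition \ref{sig}), by an argument in the style of \cite{CHS}.

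We do not settle the Question in full. By our results and those above, a counterexample would be an isometry of finite order at least $12$ of an elliptic spin manifold, and it would preserve no metric of nonnegative scalar curvature.

The paper is organized as follows. Section 2 collects the results we quote. Section 3 contains the propositions needed for the proofs. Section 4 proves the theorems, and Section 5 gives examples.

\section{Preliminaries}
\subsection*{Morse theory on a twisted sector}
The critical points of the energy $E$ on $P_fM$ are the constant paths at points of $\Fix(f)$ and the $f$-invariant geodesics \cite{Gr1}. The components of $\Fix(f)$ are closed totally geodesic submanifolds, with tangent spaces $\ker(1-df)$.

\begin{lem}\label{morse}
Let $f$ be an isometry of $M$ with finitely many fixed points, and let $k\ge1$. If every $f$-invariant geodesic has index at least $k$, then the pair $(P_fM,\Fix(f))$ is $(k-1)$-connected.
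\end{lem}
\begin{proof}
The minimum of $E$ is attained at a critical point of index $0$, so $\Fix(f)$ is nonempty and is the set of minima. As in \cite[\S16]{Mi1}, each set $\{E<a\}$ deformation retracts onto a finite-dimensional manifold of broken geodesics. On it, $E$ has compact sublevel sets and the same critical points with the same indices. By \cite[Lemma 22.5]{Mi1}, such a manifold is $(k-1)$-connected relative to the submanifold of minima when all other critical points have index at least $k$. Let $a\to\infty$.
\end{proof}

If $f$ has a fixed point, the fibration $\Omega M\to P_fM\to M$ gives an exact sequence
\begin{equation}\label{les}
\cdots\to\pi_{j+1}M\xrightarrow{\,1-f_*\,}\pi_{j+1}M\to\pi_jP_fM\to\pi_jM\xrightarrow{\,1-f_*\,}\pi_jM\to\cdots .
\end{equation}

\subsection*{Fixed point formulas}
Let $h$ be an orientation preserving isometry of a closed oriented manifold $N$ of dimension $2m$. Split $H^m(N;\C)$ into invariant positive and negative subspaces for the Hermitian form $i^m\int a\bar b$. The difference of the traces of $h$ on them is the \emph{equivariant signature} $\Sign(h)$. It is an algebraic integer when $h$ has finite order.

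\begin{thm}[Atiyah--Bott {\cite[Theorems 6.27, 8.35]{AB}}]\label{AB}
Suppose that $h$ has isolated fixed points, with oriented rotation angles $\theta_1(x),\dots,\theta_m(x)$ at $x$. Then, up to an overall sign,
\[
\Sign(h)=i^m\sum_{x}\prod_k\cot\frac{\theta_k(x)}2 .
\]
If $N$ is spin and $h$ lifts to the spin structure, then the supertrace of the lift on harmonic spinors is
\[
\sum_x\pm(i/2)^m\prod_k\operatorname{cosec}\frac{\theta_k(x)}2 .
\]
\end{thm}

We also use three standard facts on a diffeomorphism $h$ of odd prime power order $p^a$ of a closed orientable manifold \cite{Br}. The components of $\Fix(h)$ are orientable and have even codimension. The Euler characteristic of $\Fix(h)$ is the Lefschetz number of $h$. The total mod $p$ Betti number of $\Fix(h)$ is at most that of the manifold.

\subsection*{Elliptic manifolds}
Let $M$ be simply connected, with minimal model $(\Lambda V,d)$, so that $V^j=\mathrm{Hom}(\pi_jM,\Q)$. A diffeomorphism of finite order induces an automorphism of finite order of the model, which can be chosen to preserve $V$ \cite{GHV}. The manifold is \emph{elliptic} if $\dim V<\infty$.

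\begin{thm}[Grove--Halperin \cite{GH}]\label{GH}
If a simply connected $M$ has an isometry without invariant geodesics, then $M$ is elliptic and $n$ is even.
\end{thm}

For elliptic $M$ we need the following, from \cite{Ha} and \cite[\S\S32, 38]{FHT}. First,
\begin{equation}\label{FH}
\sum_{j\ \mathrm{even}}j\dim V^j\le n,\qquad \sum_{j\ \mathrm{odd}}j\dim V^j\le 2n-1 .
\end{equation}
Second, define $d_\sigma$ to be zero on $V^{\ev}$ and to be the component of $d$ in $\Lambda V^{\ev}$ on $V^{\od}$. Then $H(\Lambda V,d_\sigma)$ is a Poincar\'e duality algebra of dimension $n$. It is the first page of a convergent multiplicative spectral sequence with limit $H(\Lambda V,d)$, natural for automorphisms preserving $V$.

\section{Propositions for the proof of the theorems}
We begin with the structure of an isometry without invariant geodesics. Parts (i) and (ii) are due to Grove, and the arguments for the other parts are standard.

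\begin{prp}\label{basic}
Let $M$ be simply connected, and let $f$ be an isometry without invariant geodesics.
\begin{itemize}
\item[(i)] $f$ has exactly one fixed point $x_0$.
\item[(ii)] $1-f_*$ is bijective on every $\pi_jM$. Hence no eigenvalue of $f_*$ on $\pi_jM\otimes\C$ is $1$ or a root of unity of prime power order.
\item[(iii)] $f$ has finite order.
\item[(iv)] If $h$ is a power of $f$, the only component of $\Fix(h)$ preserved by $f$ is the one containing $x_0$.
\item[(v)] No eigenvalue of $df_{x_0}$ has odd prime power order.
\end{itemize}
\end{prp}
\begin{proof}
(i), (ii). A component of $\Fix(f)$ of positive dimension would contain a closed geodesic, which is invariant when parametrized with period $1$. So $\Fix(f)$ is finite. By Lemma \ref{morse} it is weakly equivalent to the connected space $P_fM$. This gives (i), and \eqref{les} gives the bijectivity. The characteristic polynomial of $f_*$ on $\pi_jM$ modulo torsion therefore takes the value $\pm1$ at $1$. So it is not divisible by $t-1$, nor by a cyclotomic polynomial $\Phi_{p^a}$, since $\Phi_{p^a}(1)=p$.

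(iii). Suppose that the closure $A$ of $\langle f\rangle$ in the isometry group has positive dimension. It is a compact abelian Lie group acting faithfully on $T_{x_0}M$, so some weight $\lambda$ is nontrivial on its identity component. Choose $X$ in its Lie algebra with $\lambda(\exp X)=\lambda(f)$, and put $f'=f\exp(-X)$. As $\lambda(f)\ne1$, we have $d\lambda(X)\ne0$. As $\lambda(f')=1$, the Killing field $X$ does not vanish identically on the component $N$ of $\Fix(f')$ through $x_0$. Its integral curve $c$ through a maximum of $|X|$ on $N$ is a geodesic, and $f(c(t))=\exp(X)c(t)=c(t+1)$. This is a contradiction.

(iv). On any other preserved component, $f$ has no fixed point. A minimum of the energy there would be an invariant geodesic.

(v). Suppose that an eigenvalue has order $q=p^a$, with $p$ odd and $a\geq1$. Let $N$ be the component of $\Fix(f^q)$ through $x_0$. It has positive even dimension, and $P_fN$ is connected by Lemma \ref{morse}. So every loop $\gamma$ at $x_0$ can be joined in $P_fN$ to the constant loop. If $\delta$ is the loop traced by the initial point, then $[\gamma]=\pm(1-f_*)[\delta]$ in $H_1(N)$. Thus $1-f_*$ is onto $H_1(N)$, and the $f$-invariant class $w_1(N)$ vanishes. By Theorem \ref{AB},
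\[
\Sign(f|_N)=\pm\prod_k\frac{1+\lambda_k}{1-\lambda_k},
\]
where the $\lambda_k$ are nontrivial $q$-th roots of unity. This number has negative $p$-adic valuation, so it is not an algebraic integer, a contradiction.
\end{proof}

The next two propositions prove Theorem \ref{A}.

\begin{prp}\label{spin}
Let $M$ be simply connected, with a metric of nonnegative scalar curvature. Let $f$ be an isometry with exactly one fixed point, such that $1-f_*$ is onto $\pi_2M$. Then $M$ is spin and $M\times M$ has a nonzero parallel spinor. In particular $M$ is Ricci-flat.
\end{prp}
\begin{proof}
The class $w_2(M)$ is an $f$-invariant homomorphism from $H_2(M)=\pi_2M$ to $\Z/2$. It vanishes on the image of $1-f_*$, so it is zero.

Hence $M\times M$ is an even-dimensional spin manifold with a unique spin structure. The isometry $f\times f$ preserves the orientation, so it lifts to the spin structure. It has exactly one fixed point. The second formula of Theorem \ref{AB} therefore has a single term, which is nonzero. So there is a nonzero harmonic spinor.

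By the Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\mathrm{scal}$, this spinor is parallel. A manifold with a nonzero parallel spinor is Ricci-flat \cite{W}.
\end{proof}

\begin{prp}\label{hol}
Let $M$ be simply connected and elliptic, with a metric for which $M\times M$ has a nonzero parallel spinor. For every isometry $f$, the map $1-f_*$ fails to be bijective on some $\pi_jM$.
\end{prp}
\begin{proof}
Suppose that it is always bijective. The isometry $f$ permutes the irreducible de Rham factors of $M$. Let $X$ be one of them, let $l\geq 1$ be minimal such that $f^l$ preserves $X$, and let $h$ be the induced isometry of $X$. On the summand $\bigoplus_{i<l}f_*^i\,\pi_jX$ of $\pi_jM$, modulo torsion, the determinant of $1-f_*$ equals that of $1-h_*$ on $\pi_jX$. So the latter is $\pm1$. As in Proposition \ref{basic}(ii), $h_*$ has no eigenvalue $\pm1$ on $\pi_jX\otimes\R$.

The factor $X$ has a parallel spinor, so its holonomy group is $SU(m)$ with $m\ge3$, $Sp(m)$ with $m\ge1$, $G_2$ or $Spin(7)$ \cite{W}.

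In the first two cases the space of parallel $2$-forms has dimension $1$ or $3$. In the third case the space of parallel $3$-forms has dimension $1$. The map $h^*$ acts orthogonally on this odd-dimensional space, so it has an eigenvalue $\pm1$. Parallel forms inject into cohomology, and the Hurewicz map of $X$ is onto in degrees $2$ and $3$. So $\pm1$ is an eigenvalue on $\pi_2X\otimes\R$ or $\pi_3X\otimes\R$, a contradiction.

In the last case $\dim X=8$, and the Betti numbers satisfy $b_3+b_4^+=25+b_2+2b_4^-$ \cite[\S10.6]{J}. But $X$ is elliptic, so \eqref{FH} applied to its minimal model gives
\[
b_3\le\dim V^3\le5,\qquad b_4\le\binom{b_2+1}2+\dim V^4\le10 .
\]
This is again a contradiction.
\end{proof}

For Theorem \ref{C} we compute the equivariant signature in homotopical terms.

\begin{prp}\label{sig}
Let $M$ be simply connected, elliptic and of even dimension. Let $f$ be an orientation preserving diffeomorphism of finite order with no eigenvalue $\pm1$ on $V$. Then
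\[
|\Sign(f)|^2=\frac{\det(1-f^2\mid V^{\od})}{\det(1-f^2\mid V^{\ev})}.
\]
\end{prp}
\begin{proof}
We work over $\R$. Let $A$ be a finite-dimensional Poincar\'e duality algebra of even dimension, on which $f$ acts and fixes the top class. Define its equivariant signature $s(A)$ as for a manifold. This number is unchanged when the middle degree is replaced by $I^\perp/I$, for an invariant isotropic subspace $I$. As in \cite{CHS}, this has three consequences.
\begin{itemize}
\item[(a)] If $A$ has an invariant differential that does not hit the top class, then $H(A)$ is a Poincar\'e duality algebra and $s(H(A))=s(A)$. Take $I$ to be the boundaries.
\item[(b)] If $A$ has an invariant multiplicative filtration and $\mathrm{gr}A$ satisfies Poincar\'e duality, then $s(\mathrm{gr}A)=s(A)$. Take $I$ to be the part of filtration more than half that of the top class.
\item[(c)] $s(A\otimes A')=\pm s(A)s(A')$.
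\end{itemize}
Put $P=(\Lambda V,d_\sigma)$. Its top class survives in the spectral sequence of Section 2, since the limit is nonzero in degree $n$. So (a) and (b) give $\Sign(f)=\pm s(H(P))$.

Since $f$ has no real eigenvalue on $V$, each $V^j\otimes\C$ has a basis of conjugate pairs of eigenvectors. Let $v,\bar v$ be an odd pair, with eigenvalues $\mu,\bar\mu$. The Hermitian form on $\Lambda(v,\bar v)$ has opposite signs on $v$ and $\bar v$, so $s=\pm(\mu-\bar\mu)$. By (c), every such representation $W$ in odd degrees satisfies
\begin{equation}\label{ext}
|s(\Lambda W)|^2=\det(1-f^2\mid W).
\end{equation}

Let $x_i,\bar x_i$ be the even pairs, with eigenvalues $\nu_i,\bar\nu_i$. Choose $N\equiv1$ modulo the order of $f$, so large that all $x_i^N$ are boundaries in $P$. Let $U$ be the real form of the span of the $x_i^N$ and $\bar x_i^N$. Let $Y$ be a copy of $U$ with degrees lowered by one, and extend the differential to $P\otimes\Lambda Y$ by the isomorphism $Y\to U$. Ignoring degrees, $Y\cong V^{\ev}$ as representations. We compute $s(H(P\otimes\Lambda Y))$ in two ways.

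First, choose an equivariant linear map $\eta:Y\to P$ with $d\eta(y)=dy$. Replacing $y$ by $y-\eta(y)$ shows that $H(P\otimes\Lambda Y)\cong H(P)\otimes\Lambda Y$.

Second, the $x_i^N,\bar x_i^N$ form a regular sequence. So $P\otimes\Lambda Y$ is equivariantly quasi-isomorphic to $R\otimes\Lambda V^{\od}$, where $R=\Lambda V^{\ev}/(U)$. This is a Poincar\'e duality algebra. Its differential lowers word length in $V^{\od}$, so (a) applies.

We conclude that
\[
s(H(P))\,s(\Lambda Y)=\pm s(R)\,s(\Lambda V^{\od}).
\]
The middle degree of $\C[x,\bar x]/(x^N,\bar x^N)$ has the basis $x^a\bar x^{N-1-a}$, $0\le a<N$, and the Hermitian form is definite on it. So this algebra has
\[
s=\pm\frac{\nu^N-\nu^{-N}}{\nu-\nu^{-1}}=\pm1 .
\]
Hence $s(R)=\pm1$ by (c), and \eqref{ext} completes the proof.
\end{proof}

Now let $f$ be an isometry without invariant geodesics of a simply connected $M$. By Theorem \ref{GH}, $M$ is elliptic of even dimension. Since $df_{x_0}$ has no eigenvalue $1$, the map $f$ preserves the orientation. Proposition \ref{basic} allows us to apply both Theorem \ref{AB} and Proposition \ref{sig}, and we obtain
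\begin{equation}\label{key}
\frac{\det(1+df_{x_0})}{\det(1-df_{x_0})}=\frac{\det(1-f^2\mid V^{\od})}{\det(1-f^2\mid V^{\ev})}.
\end{equation}
The right hand side is nonzero, so $-1$ is not an eigenvalue of $df_{x_0}$.

\section{Main theorem}
\begin{proof}[Proof of Theorem \ref{A}]
Lift $f$ and both metrics to the universal cover. An invariant geodesic of the lift projects to an $f$-invariant geodesic of the same index. So we may assume that $M$ is simply connected.

Suppose that $f$ has no invariant geodesic. By Proposition \ref{basic}, it has exactly one fixed point and $1-f_*$ is bijective on all homotopy groups. By Theorem \ref{GH}, $M$ is elliptic. These statements do not involve the metric, so we may now use $m_0$. Proposition \ref{spin} gives a parallel spinor on $M\times M$, which contradicts Proposition \ref{hol}.

For the second statement, suppose that $\Fix(f)$ is finite and that every invariant geodesic has index at least $2$. By Lemma \ref{morse}, the pair $(P_fM,\Fix(f))$ is $1$-connected. As $P_fM$ is connected, $\Fix(f)$ is a single point and $\pi_1P_fM=0$. By \eqref{les}, $1-f_*$ is onto $\pi_2M$. Proposition \ref{spin} then shows that $m_0$ is Ricci-flat.
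\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
(i). By Cheeger and Gromoll \cite{CG}, the universal cover is a Riemannian product $\R^k\times N$, with $N$ closed and simply connected. Every lift of $f$ is a product $a\times h$. The Euclidean isometry $a$ fixes a point or translates a line, so there is an affine map $c_1:\R\to\R^k$ with $a(c_1(t))=c_1(t+1)$.

If $\dim N>0$, Theorem \ref{A} gives an $h$-invariant geodesic $c_2$, and $(c_1,c_2)$ projects to an $f$-invariant geodesic. If $N$ is a point, then $M$ is flat. In that case $f$ has an invariant geodesic exactly when some lift has one. A Euclidean isometry has an invariant geodesic if its linear part has the eigenvalue $1$ and it has no fixed point. If it has the eigenvalue $1$ and a fixed point, then $\Fix(f)$ has a component of positive dimension, which contains a closed geodesic. If no lift has the eigenvalue $1$, then no lift translates a line, so $f$ has no invariant geodesic.

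(ii). The fundamental group is finite by Myers' theorem, so Theorem \ref{A} gives an invariant geodesic $c$ of index at most $1$. If $c|_{[0,1]}$ were longer than $2\pi$, it would contain two disjoint segments longer than $\pi$. Each supports a vector field that vanishes at its ends and has negative second variation. The index would then be at least $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}\,(i)]
Suppose that $f$ has no invariant geodesic. Some rational homotopy group of $M$ is nonzero, so Proposition \ref{basic}(ii) excludes prime power orders. Thus $p$ is odd, and all eigenvalues on $V$ have order $2p$. The same holds for the eigenvalues of $df_{x_0}$, by Proposition \ref{basic}(v) and \eqref{key}.

Let $v$ be a valuation on the algebraic numbers with $v(p)=1$. For $\lambda$ of order $2p$,
\[
v(1-\lambda)=0,\qquad v(1+\lambda)=v(1-\lambda^2)=\frac1{p-1}.
\]
So \eqref{key} gives $n=\dim V^{\od}-\dim V^{\ev}$. But $\dim V^{\od}\le(2n-1)/3$ by \eqref{FH}, a contradiction.
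\end{proof}

\begin{proof}[Proof of Theorem \ref{C}\,(ii)]
Suppose that $f$ has no invariant geodesic. By Proposition \ref{basic}, it acts on $H_3(M)=\Z^2$ with eigenvalues $e^{\pm i\pi/3}$. Let $\lambda_1^{\pm1},\lambda_2^{\pm1},\lambda_3^{\pm1}$ be the eigenvalues of $df_{x_0}$. Identity \eqref{key} reads
\begin{equation}\label{three}
\prod_{k=1}^3\left|\frac{1+\lambda_k}{1-\lambda_k}\right|^2=3 .
\end{equation}
Let $v$ be a valuation with $v(3)=1$. By Proposition \ref{basic}(v), $v(1-\lambda_k)=0$. Also $v(1+\lambda_k)=1/(2\cdot3^{j-1})$ if $\lambda_k$ has order $2\cdot3^j$ with $j\ge1$, and $v(1+\lambda_k)=0$ otherwise. These three numbers add up to $1/2$. So either all $\lambda_k$ have order $18$, or one of them has order $6$.

Write $b$ for the total mod $3$ Betti number. By Poincar\'e duality, a closed connected orientable manifold of even dimension with $b\le3$ has $\chi=b$. The fixed set of a power of $f$ of $3$-power order has $b\le4$.

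\emph{Case 1: all $\lambda_k$ have order $18$.} Then $f^6$ has order $3$ and acts trivially on homology, so $\chi(\Fix(f^6))=0$. The point $x_0$ is isolated in this set. The rest of it has $b\le3$ and $\chi=-1$, which is impossible.

\emph{Case 2: $\lambda_1$ has order $6$.} Its factor in \eqref{three} equals $3$, so $\lambda_3=-\lambda_2^{\pm1}$. Let $g$ generate the Sylow $3$-subgroup of $\langle f\rangle$. At $x_0$ it has the eigenvalues $e^{\pm2\pi i/3}$ once and $\alpha^{\pm1}$ twice, for some $\alpha$ of order $3^j$ with $j\ge0$.

The map $g$ acts on $H_3(M)$ with order $3$. Hence $|\Sign(g)|=\sqrt3$ and $\chi(\Fix(g))=3$, and so $b(\Fix(g))=3$. If $\Fix(g)$ consisted of a point and a component with $b=2$, both would be preserved by $f$, against Proposition \ref{basic}(iv). So $\Fix(g)$ is connected or consists of three points.

Suppose $j=0$. Then $\Fix(g)$ is a connected $4$-manifold. Its normal bundle is trivial because $H^2(M;\Z)=0$, so it is spin. Its intersection form is then even and has even rank, which contradicts $\chi=3$.

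Suppose $j\ge1$. Then $x_0$ is isolated, so $\Fix(g)=\{x_0,x_1,f(x_1)\}$. The last two points contribute equally to $\Sign(g)$. If $j=1$, each contribution has absolute value $3^{-3/2}$, and their sum cannot have absolute value $\sqrt3$.

It remains to treat $j\ge2$. Choose the generator $g$ so that $\alpha=e^{2ia}$ with $a=\pi/3^j$. The component $\Sigma$ of $\Fix(g^3)$ through $x_0$ is an orientable surface. On it, $f$ preserves the orientation and has one fixed point, so $\Sigma$ is not a sphere. Thus $b(\Sigma)\ge4$, and $\Sigma=\Fix(g^3)$ contains $x_1$.

At $x_1$, the map $g$ rotates $T\Sigma$ by $\pm2\pi/3$. The eigenvalues of $g^3$ on the normal bundle are constant along $\Sigma$. So the other two rotation angles of $g$ at $x_1$ are $\pm2a'$ and $\pm2a''$, with $a',a''\in a+\frac\pi3\Z$. Theorem \ref{AB} gives
\begin{equation}\label{cot}
|\cot^2a\pm2\cot a'\cot a''|=3 .
\end{equation}
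Put $u=\cot a$, so that $u>2.7$. Each of $|\cot a'|$ and $|\cot a''|$ is either $u$ or one of the numbers $w=\cot(\frac\pi3\pm a)$, and $0<w<1.2$.
\begin{itemize}
\item If both equal $u$, the left side of \eqref{cot} is at least $u^2>3$.
\item If neither does, it is at least $u^2-2.88>3$.
\item If exactly one does, it is $u|u\pm2w|$. For $j\ge3$ we have $u>8$, and this exceeds $3$. For $j=2$ we have $u\approx2.747$, and $w\approx1.192$ or $0.176$. The four possible values are approximately $1.00$, $6.58$, $8.52$ and $14.10$.
\end{itemize}
So \eqref{cot} has no solution, and the proof is complete.
\end{proof}

\section{Examples}
\begin{exam}
Let $M$ be a simply connected homogeneous space or biquotient of a compact Lie group, with the metric induced by a bi-invariant one. This metric has nonnegative curvature. Let $G$ be any finite group of its isometries, not necessarily contained in a connected group. By Theorem \ref{A}, for \emph{every} Riemannian metric on the orbifold $[M/G]$, every twisted sector contains a nonconstant closed geodesic.
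\end{exam}

\begin{exam}
The rotation of order $6$ of the hexagonal flat torus has one fixed point and no invariant geodesic. So the flat case of Corollary \ref{B} does occur. If $V$ is taken to be $H^1$, both sides of \eqref{key} equal $3$, and $n=\dim V^{\od}$. The proof of Theorem \ref{C}(i) rests on the impossibility of this equality for simply connected manifolds.
\end{exam}

\begin{exam}\label{ex}
Put $\omega=e^{2\pi i/3}$, and consider
\[
W=\{z\in\C^4\mid z_0^3+z_1^2+z_2^2+z_3^2=1\},\qquad f(z)=(\omega z_0,-z_1,-z_2,-z_3).
\]
By the results of Brieskorn, Pham and Milnor \cite[\S\S8, 9]{Mi2}, $W$ is homotopy equivalent to $S^3\vee S^3$, and $f$ acts on $H_3(W)$ by a matrix $A$ with characteristic polynomial $t^2-t+1$. Moreover $W$ is the interior of a compact manifold whose boundary is a homotopy $5$-sphere, and hence is $S^5$.

The one-point compactification $M$ of $W$ is therefore a closed, smoothable, $2$-connected $6$-manifold with $b_3=2$. By Smale \cite{S} it is homeomorphic to $S^3\times S^3$. The map $f$ extends to a homeomorphism of $M$ of order $6$, whose only fixed point is the point at infinity.

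Since $S^3\times S^3$ is a group, composition gives an isomorphism $\pi_3M\otimes\pi_jS^3\to\pi_jM$. Under it, $f_*$ corresponds to $A\otimes1$. As $\det(1-A)=1$, the map $1-f_*$ is bijective on every homotopy group. By \eqref{les}, the twisted sector $P_fM$ is contractible.

Thus $f$ satisfies conditions (i), (ii) and (iii) of Proposition \ref{basic}. The proof of Theorem \ref{C} excludes such a map only by using the derivative at the fixed point.
\end{exam}

\end{document}
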